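\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bpi}{\bar\pi}
\newcommand{\uy}{\underline y}
\newcommand{\oy}{\overline y}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\renewcommand{\epsilon}{\varepsilon}

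\title[SOS level lines throughout the rigid phase]{The limiting law of SOS level lines above a wall throughout the rigid phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $(2+1)$D Solid-On-Solid model above a hard wall in an $L\times L$ box. At low temperature, its top level lines near a side of the box, rescaled by $(L^{2/3},L^{1/3})$, were conjectured to converge to the Brownian line ensemble with geometric area tilts of Caputo, Ioffe and Wachtel. Earlier results on these level lines rely on cluster expansions and require the inverse temperature $\beta$ to be large. We prove the convergence for every $\beta$ above the roughening point $\beta_R$. It holds around all but $o(L)$ points of the side, and around the midpoint for a set of side lengths of density one. The ratio of consecutive area tilts is $e^{4\beta}$ throughout this range.
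\end{abstract}

\maketitle

\section{Introduction}

A crystal surface that rests on a hard substrate is lifted by its own fluctuations. Below the roughening temperature it rises through a stack of flat terraces, whose edges are pressed against the boundary of the sample and against one another.

The basic model for this effect is the $(2+1)$D Solid-On-Solid (SOS) surface. For large $\beta$, Bricmont, El Mellouki and Fr\"ohlich~\cite{BEF} showed that a wall raises it to a height of order $\log L$ in a box of side $L$. Caputo et al.~\cite{CLMST14,CLMST16} identified this height, found the limit shapes of the level lines, and bounded their distance from the sides by $L^{1/3+o(1)}$. Caddeo, Kim and Lubetzky~\cite{CKL} gave a lower bound of order $L^{1/3}$. Recently Chen, Hegde, Kim and Serio~\cite{CHKS} proved that $L^{1/3}$ and $L^{2/3}$ are the exact scales, and they describe the scaling limit as the subject of ongoing work. For the $|\nabla\phi|^p$ models with $p>1$ the level lines live on different scales, and Chen and Lubetzky~\cite{CL} showed that they converge to independent Ferrari--Spohn diffusions.

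In the SOS model the top level lines share one scale. Their conjectured limit is the line ensemble constructed by Caputo, Ioffe and Wachtel~\cite{CIWa,CIWb}. Dembo, Lubetzky and Zeitouni~\cite{DLZ} showed that it also arises under free boundary conditions. Its uniqueness, Gibbs states and correlations were studied in~\cite{CG,BCG,GW}, and it is the limit of area-tilted random walks~\cite{Serio,HKS}. What separates such models from the surface itself is that true level lines interact through a potential with no definite sign, which could pin them to each other. This is delicate even for one line and large $\beta$; see~\cite{IST} and~\cite[\S1.4]{CHKS}.

In this work we derive the line ensemble from the SOS surface, assuming only that the surface without the wall is rigid.

For a finite $\Lambda\subset\Z^2$ and $g:\Z^2\setminus\Lambda\to\Z$, let $\pi_\Lambda^g$ be the law on functions $h:\Z^2\to\Z$ equal to $g$ off $\Lambda$ that is proportional to $\exp(-\beta\sum|h_x-h_y|)$, the sum running over the edges that meet $\Lambda$. Let $\bpi_\Lambda^g$ be this law conditioned on $h\ge0$ in $\Lambda$. We write $\pi_\Lambda=\pi_\Lambda^0$, and our object of study is
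\[
\P_L=\bpi^{\,0}_{\Lambda_L},\qquad \Lambda_L=\{1,\dots,L\}^2 .
\]
The surface is \emph{rigid} if $\sup_\Lambda\pi_\Lambda(h_0^2)<\infty$. This holds exactly when $\beta>\beta_R$, where $\beta_R\in(0,\infty)$ is the roughening point~\cite{FS,EL,Lam}. By a theorem of Lammers~\cite{Lam}, in the rigid phase $\pi_\Lambda$ converges to a measure $\pi$ as $\Lambda\uparrow\Z^2$, and
\begin{equation}\label{eq:sharp}
\pi(h_xh_y)\le Ce^{-c|x-y|}.
\end{equation}
Set
\[
\lambda=e^{4\beta},\qquad p_n=\pi(h_0=n),\qquad N_n=1/p_n,\qquad H=\Big\lfloor\frac{\log L}{4\beta}\Big\rfloor,\qquad r=H^2 .
\]
We will see that $\lambda^{-n}N_n$ has a positive finite limit, so that $N_H\asymp L$.

All distances are in the $\ell^\infty$ norm. Paths make nearest-neighbor steps, and $*$-paths may also make diagonal steps. To discard microscopic fluctuations, define the \emph{plateau} $\cP_n$ as the set of sites that are joined to a site at distance $r$ by a $*$-path in $\{h\ge n\}$. The $n$th level line, seen from the bottom side, is
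\[
\rho_n(x)=L\wedge\min\{y\ge0:(x,y)\in\cP_n\},
\]
interpolated linearly in $x$. Different level lines may leave the side at different places, so we count them from the top one that is present at a given location $z\in\{1,\dots,L\}$:
\[
n_*(z)=\max\big\{n:\dist(\cP_n,(z,0))\le e^{3\beta H}\big\}\qquad(\text{note that }e^{3\beta H}\asymp L^{3/4}).
\]

For $a>0$, take $k$ standard Brownian bridges on $[-T,T]$ with zero endpoints, condition them on $X_1>\dots>X_k>0$, and tilt their law by
\begin{equation}\label{eq:tilt}
\exp\Big(-a\sum_{i=1}^k\lambda^{i-1}\int_{-T}^TX_i(t)\,dt\Big).
\end{equation}
As $k,T\to\infty$, these laws increase stochastically to a stationary line ensemble $\mu_{a,\lambda}$ \cite[Theorem~1.5]{CIWb}. Here and below, convergence means weak convergence of any finite number of top lines, uniformly on compact intervals.

\begin{theorem}\label{thm:main}
For every $\beta>\beta_R$ there is $\sigma=\sigma(\beta)>0$ such that the following holds. Under $\P_L$, put $N=N_{n_*(z)}$ and
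\[
X_i^{L,z}(t)=\frac{\rho_{n_*(z)-i+1}(z+tN^{2/3})}{\sigma N^{1/3}}\qquad(i\ge1,\ t\in\mathbb R).
\]
\begin{enumerate}[(a)]
\item For every $\epsilon>0$ there is $M$ such that, with probability tending to one, $|n_*(z)-H|\le M$ for all $z\in[\epsilon L,(1-\epsilon)L]$. In particular $N\asymp L$.
\item There are sets $E_L$ of size $o(L)$ such that $X^{L,z_L}$ converges in law to $\mu_{\sigma,e^{4\beta}}$ as $L\to\infty$, for every choice of $z_L\in\{1,\dots,L\}\setminus E_L$.
\item The same convergence holds for $z_L=\lfloor L/2\rfloor$ along a set of integers $L$ of density one.
\end{enumerate}
\end{theorem}

\begin{remark}
The constant $\sigma^2$ is the diffusivity of a single step in the model without a wall (Proposition~\ref{prop:walk}). Part (b) excludes no side lengths, so it covers those at which a new terrace is about to appear and $n_*$ may be random. We do not determine $n_*$ beyond (a), and we do not show that it is the highest terrace in the whole box.
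\end{remark}

The key part of the proof is the treatment of the interaction between level lines. We explore the lines one after the other, so that each is a single step in a random domain. By Ginibre's inequality, the partition function of a step, relative to the flat surface, can only increase when the domain is enlarged. We may therefore replace the whole lower boundary by finitely many distant pinned sites. Each of them costs a factor $p_1/p_0<1$ if the step passes on its wrong side. As their number grows, this upper bound decreases to the weight of a Brownian bridge that avoids the boundary, which is also a lower bound. This rules out pinning, however strong the interaction is. Monotonicity has been used against pinning to a flat wall in the Ising and Potts models~\cite{PV,IOVW}; the reduction to finitely many sites appears to be new.

The rest of the argument builds on known schemes, which we carry out without expansions. The percolation representation is that of~\cite{Shef,LO,Lam}. The random walk description of a step follows the Ornstein--Zernike method of Campanino, Ioffe and Velenik~\cite{CIV}. The a priori bounds use the droplet growth idea of~\cite{CLMST16}, and an induction over levels in the spirit of~\cite{CIWa,HKS,CHKS}.

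Several questions remain, among them the identification of the exceptional set, the limit of the lines at diverging depth below the top, and the behavior of $\sigma$ as $\beta\downarrow\beta_R$.

\section{Proof of main result}\label{sec:main}

Fix $\beta>\beta_R$. Constants $c,C>0$ may depend on $\beta$ and change from line to line, and $B_k(x)$ is the ball of radius $k$ about $x$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $L^{-\omega(1)}$. We use without further mention that $\pi_\Lambda^g$ and $\bpi_\Lambda^g$ satisfy the FKG inequality and increase stochastically with $g$ and with the position of the wall~\cite{CLMST14}. In particular $\pi_\Lambda^g\preceq\bpi_\Lambda^g$, and $\bpi_\Lambda^{\,0}$ increases with $\Lambda$.

Let $\cL_n$ be the set of sites that are joined to a site at distance $r$ by a $*$-path in $\{h<n\}$. By planar duality,
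\begin{equation}\label{eq:dual}
\text{a rectangle with sides longer than $2r$ that misses $\cL_n$ meets $\cP_n$ in every column.}
\end{equation}

Let $R$ be a lattice rectangle, $\partial R$ its inner boundary, and $R^\circ$ the set of sites at distance more than $10r$ from $R^c$. Call $\Lambda\subset R$ a \emph{rough rectangle} if every site of $R\setminus\Lambda$ is joined to $R^c$ by a path in $\Lambda^c$ of diameter at most $3r$.

For a height $v$ at distance at least $100r$ from the top and bottom of $R$, we define a step boundary condition $g_v:\Lambda^c\to\{0,1\}$. Remove from $\Lambda^c$ the infinite component of $\Lambda^c\cap\{x_2>v\}$. Put $g_v=0$ on the infinite component of what remains, and $g_v=1$ on the rest of $\Lambda^c$. Both level sets of $g_v$ are then connected, and $g_v=\one_{\{x_2>v\}}$ except within distance $3r$ of the two points of the vertical sides at height $v$.

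Rough rectangles arise as follows. Suppose that $R\subset\Lambda_L$, that $m<n$, and that
\begin{equation}\label{eq:ring}
\partial R\cap\cL_m=\emptyset,\qquad \partial R\cap\{x_2\ge v\}\cap\cL_n=\emptyset .
\end{equation}
Let $\psi=n$ above height $v+2r$ and $\psi=m$ elsewhere. Reveal $h$ outside $R$, on $\partial R$, on the components of $R\cap\{h<\psi\}$ that meet $\partial R$, and on their neighbors. Under~\eqref{eq:ring} the unrevealed set $\Lambda$ is a rough rectangle, and $h\ge\psi$ on its outer boundary. Hence
\begin{equation}\label{eq:compare}
\text{the conditional law of $h$ in $\Lambda$ dominates $\bpi_\Lambda^g$ for every $g\le\psi$.}
\end{equation}

Given $z$ and $N$, the \emph{scaled coordinates} $(t,x)$ refer to the point $(z+tN^{2/3},\sigma N^{1/3}x)$. The theorem rests on two propositions. The first treats finitely many lines.

\begin{proposition}\label{prop:window}
Fix $k\ge1$, $T,\epsilon>0$ and $b<\alpha_k<\dots<\alpha_1<b'$. Let $X$ consist of $k$ Brownian bridges on $[-T,T]$ with $X_i(\pm T)=\alpha_i$, conditioned on $b<X_k<\dots<X_1<b'$ and tilted by~\eqref{eq:tilt} with $a=\sigma$. Let $n=H+O(1)$ and $N=N_n$, let $R$ be $[-T,T]\times[b,b']$ in scaled coordinates, and let $\Lambda\subset R$ be a rough rectangle. Let $h\sim\bpi_\Lambda^g$, where
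\[
g=n-k+\sum_{i=1}^kg_{v_i},\qquad v_i=\lfloor\sigma N^{1/3}\alpha_i\rfloor .
\]
For large $L$, uniformly in $\Lambda$, each of the following holds with probability at least $1-\epsilon$ under a suitable coupling of $h$ and $X$:
\begin{enumerate}[(i)]
\item for all $i\le k$, no site of $\cL_{n-i+1}\cap R^\circ$ lies above $X_i+\epsilon$;
\item for all $i\le k$, no site of $\cP_{n-i+1}\cap R^\circ$ lies below $X_i-\epsilon$.
\end{enumerate}
\end{proposition}

The second provides a priori bounds under $\P_L$.

\begin{proposition}\label{prop:apriori}
Fix $\epsilon>0$. There is $M$ for which Theorem~\ref{thm:main}(a) holds. Moreover, for each $z$ there are disjoint events $\cA_n(z)$, $|n-H|\le M$, determined by the heights in $\{x_2\ge L^{4/5}\}$, with the following properties.
\begin{enumerate}[(i)]
\item $\liminf_L L^{-1}\sum_{z=1}^L\sum_n\P_L(\cA_n(z))\ge1-3\epsilon$.
\item Fix $T\ge C$. On $\cA_n(z)$, outside an event of probability $Ce^{-cT}+o(1)$ uniformly in $z$, we have $n_*(z)=n$, and for all $0\le k\le H/2$ the set $\cL_{n-k}$ misses
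\[
\big\{|x_1-z|\le TN_n^{2/3},\quad C(T+k)\lambda^{-k/3}N_n^{1/3}\le x_2\le\sqrt L\,\big\}.
\]
\end{enumerate}
\end{proposition}

We prove them in Sections~\ref{sec:window} and~\ref{sec:apriori}, after preparations in Sections~\ref{sec:flat} and~\ref{sec:step}.

\subsection{Proof of Theorem~\ref{thm:main} modulo Propositions~\ref{prop:window} and~\ref{prop:apriori}}

Write $\mu=\mu_{\sigma,\lambda}$. We use the following criterion. Suppose that for all $k_0,T_0,\delta$ and all large $L$, an ensemble $Z^L$ can be coupled with $X^-,X^+\sim\mu$ so that, with probability at least $1-\delta$,
\begin{equation}\label{eq:sandwich}
X_i^--\delta\le Z_i^L\le X_i^++\delta\quad\text{on $[-T_0,T_0]$, for all }i\le k_0 .
\end{equation}
Then $Z^L$ converges in law to $\mu$. Indeed, as $\delta\to0$, any limit point of the law of $(X^-,X^+)$ on these lines and times is an ordered coupling of two equal laws, so it lives on the diagonal.

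Fix $\epsilon$, and take sequences $L,z,n$ along which $\P_L(\cA_n(z))$ is bounded away from zero. We verify~\eqref{eq:sandwich} for $X^{L,z}$ under $\P_L(\,\cdot\mid\cA_n(z))$. The event $\cA_n(z)$ is determined outside the rectangles used below, so the conditioning does not affect the comparisons. Recall from~\cite[Lemma~2.2]{CIWb} that area-tilted ensembles increase stochastically with their endpoints, floor and ceiling, and decrease with their tilts.

\emph{Upper bound.} Take $T$ large and then $k$ large. Put $b=C(T+k)\lambda^{-k/3}$ and $b'=CT+2$, and choose the $\alpha_i$ in $(b'-1,b')$. By Proposition~\ref{prop:apriori}(ii), with conditional probability close to one, the scaled rectangle $[-T,T]\times[b,b']$ satisfies~\eqref{eq:ring} with $m=n-k$ and with $v$ at scaled height $CT$. By~\eqref{eq:compare}, Proposition~\ref{prop:window}(i) and~\eqref{eq:dual}, we can then arrange that $X_i^{L,z}\le X_i+\delta/2$ on $[-T_0,T_0]$ with probability close to one.

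To bound $X$ we shift by a parabola, as in~\cite{BCG}. Let $\varphi(t)=b+b't^2/T^2$. Remove the ceiling, and raise the floor and all endpoints to $\varphi$. By the Cameron--Martin formula, the result is $\varphi$ plus an ensemble with zero floor, zero endpoints, and tilts
\[
\sigma\lambda^{i-1}-\varphi''\ge(\sigma-\varphi'')\lambda^{i-1}.
\]
So $X$ is dominated by $\varphi$ plus a sample of $\mu_{\sigma-\varphi'',\lambda}$. Both $\varphi''$ and $\sup_{[-T_0,T_0]}\varphi$ are as small as we wish, and $\mu_{a,\lambda}$ is continuous in $a$ by Brownian scaling. This gives the right inequality in~\eqref{eq:sandwich}.

\emph{Lower bound.} Now let $R$ be the scaled rectangle $[-T,T]\times[-\delta/4,b']$, which extends below the box, and choose the $\alpha_i$ in $(-\delta/4,0)$. When $n_*(z)=n$, the set $\cP_{n+1}$ misses $R$. Reveal $h$ outside $R$, on $\partial R$, on the components of $R\cap\{h>n\}$ that meet $\partial R$, and on their neighbors. Let $\Lambda_0$ be the unrevealed part of $R\cap\Lambda_L$. Its boundary values are $0$ on the row $x_2=0$ and at most $n$ elsewhere.

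The set $\Lambda=\Lambda_0\cup(R\cap\{x_2\le0\})$ is a rough rectangle. Under $\bpi_\Lambda^g$ the heights on the row $x_2=0$ are nonnegative, and $g=n$ above that row. So $\bpi_\Lambda^g$ dominates the conditional law of $h$ in $\Lambda_0$. By Proposition~\ref{prop:window}(ii) we can arrange that $X_i^{L,z}\ge X_i-\delta/4$ on $[-T_0,T_0]$ with probability close to one.

As $b'\to\infty$, the law of $X$ converges in total variation to the ensemble with no ceiling. That ensemble dominates the one with zero endpoints and zero floor, lowered by $\delta/4$. For large $k$ and $T$ we obtain the left inequality in~\eqref{eq:sandwich}.

Let $d\le1$ be a bounded-Lipschitz metric for weak convergence. What we have shown, together with Proposition~\ref{prop:apriori}(i), gives
\[
\limsup_{L\to\infty}\frac1L\sum_{z=1}^Ld\big(\mathrm{Law}(X^{L,z}),\mu\big)\le3\epsilon .
\]
Since $\epsilon$ is arbitrary, (b) follows from Markov's inequality. Part (a) is contained in Proposition~\ref{prop:apriori}.

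For (c), fix $J$ and consider a block $\lambda^H\le L<\lambda^{H+1}$. Within it the definitions of $\cP_n$ and $n_*$ do not change, and both increase with $h$. For $0\le j<J$ put $L_j=\lceil\lambda^{H+j/J}\rceil$, and choose $z_j\notin E_{L_j}$ within $o(L_j)$ of $L_j/2$. Once each $z_j$ is translated to the origin, the boxes $\Lambda_{L_j}$ are nested, so the measures are stochastically ordered.

Let $e_j$ be the mean under $\P_{L_j}$ of $n_*(z_j)$ truncated to $[H-M,H+M]$, where $M$ corresponds to $\epsilon=1/4$. The $e_j$ increase, so $e_{j+2}-e_{j-1}\le J^{-1/2}$ for all but $O(\sqrt J)$ indices $j$. Take such a $j$ and $L\in[L_j,L_{j+1}]$. The box $\Lambda_L$, with $\lfloor L/2\rfloor$ moved to the origin, lies between boxes $j-1$ and $j+2$. Under a monotone coupling the three values of $n_*$ agree with probability at least $1-J^{-1/2}-o(1)$, and then the three ensembles are ordered. By (b), this gives~\eqref{eq:sandwich} with $\delta=2J^{-1/2}$. Letting $J\to\infty$ slowly proves (c). \qed

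\section{Estimates for the flat surface}\label{sec:flat}

\subsection{Clusters}
Given $h$, independently declare each edge $xy$ with $h_xh_y>0$ open with probability $1-e^{-2\beta(|h_x|\wedge|h_y|)}$. All other edges are closed. The components of the open graph $\omega$, singletons included, are called \emph{clusters}, and $\cC_x$ is the cluster of $x$. Under $\pi_\Lambda$, the pair $(h,\omega)$ has weight
\begin{equation}\label{eq:rc}
\prod_xe^{-4\beta|h_x|}\prod_{xy\in\omega}\big(e^{2\beta(|h_x|\wedge|h_y|)}-1\big).
\end{equation}
This is a product over clusters. So if we reveal the clusters that meet a given set, the field on the remaining set $\Lambda'$ has law $\pi_{\Lambda'}$. The analogous statement holds in the presence of a wall.

Summing over signs multiplies~\eqref{eq:rc} by $2^{\#\{\text{clusters}\}-\#\{x:h_x=0\}}$. Every factor is then log-supermodular in $(|h|,\omega)$, so this pair satisfies the FKG inequality (cf.~\cite{LO,Lam}). Conditioning on $h=0$ at some sites removes them from the domain. Hence the law of $(|h|,\omega)$ increases with $\Lambda$, the measure $\pi_\Lambda$ is defined by a limit for infinite $\Lambda$, and
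\begin{equation}\label{eq:zero}
\pi_\Lambda(h\equiv0\text{ on }V)\text{ decreases with $\Lambda$ and is at least }p_0^{|V|}.
\end{equation}
Also $\pi_\Lambda(h_xh_y)=\pi_\Lambda(|h_xh_y|;\,y\in\cC_x)\le\pi(h_xh_y)$, so~\eqref{eq:sharp} gives $\pi_\Lambda(\diam\cC_x\ge k)\le Ce^{-ck}$ for every $\Lambda$. Revealing clusters one at a time, we get for finite $A$ and $K\ge1$
\begin{equation}\label{eq:moment}
\pi_\Lambda\Big[\exp\Big(c\sum_{\cC\cap A\ne\emptyset,\ \diam\cC\ge K}\diam\cC\Big)\Big]\le\exp\big(C|A|e^{-cK}\big).
\end{equation}
Finally, couple $\pi_\Lambda$ and $\pi_{\Lambda\cap B_k(x)}$ monotonically, revealing first the clusters of the larger configuration that meet $B_k(x)^c$. Off these clusters the two conditional laws agree. Thus
\begin{equation}\label{eq:mix}
\|\pi_\Lambda-\pi_{\Lambda'}\|_{\mathrm{TV}(B_{k/2}(x))}\le Ce^{-ck}\qquad\text{if }\Lambda\cap B_k(x)=\Lambda'\cap B_k(x).
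\end{equation}

\subsection{Exploring up to a level}\label{sec:explore}
Let $h\sim\pi_\Lambda^g$ and $s\in\Z$. Independently mark each edge $xy$ with probability $(1-e^{-2\beta(s-h_x\vee h_y)})_+$. Let $\Xi\subset\{h<s\}$ be the set of sites of $\Lambda$ that are joined to $\Lambda^c$ by marked edges. When $h_x<s$,
\[
e^{-\beta|h_x-h_y|}\,\P(xy\text{ is unmarked}\mid h)=e^{-\beta(s-h_x)}e^{-\beta|h_y-s|}.
\]
Write $Z$ for partition functions, with the energy summed over one fixed set of edges that contains all those meeting $\Lambda$. The last identity gives
\begin{equation}\label{eq:explore}
Z_\Lambda^g=\sum_{\Xi,\,h|_\Xi}W(\Xi,h|_\Xi)\,Z_{\Lambda\setminus\Xi}^{g'},\qquad g'=s\text{ on }\Xi,\quad g'=g\vee s\text{ off }\Lambda,
\end{equation}
where the weight $W$ depends on $g$ only through $g\wedge s$. In particular, given the exploration, the rest of the field has law $\pi_{\Lambda\setminus\Xi}^{g'}$. The same holds with the wall, and for the symmetric exploration down to a level.

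Call $\Lambda$ \emph{hole-free} if $\Lambda^c$ has no finite component. Start from $g=0$, and explore up to the levels $1,2,\dots$ in turn with fresh marks. This leaves unexplored sets $\Lambda\supset D_1\supset D_2\supset\cdots$, with $\{h\ge k\}\subset D_k$. The field in $D_k$ has boundary condition $k$, and $D_k$ is hole-free if $\Lambda$ is.

\begin{lemma}\label{lem:spike}
The sequence $\lambda^np_n$ has a limit in $(0,\infty)$. For all $\Lambda$, $x\ne y$ and $n\ge1$,
\[
\pi_\Lambda(h_x\ge n)\le Ce^{-4\beta n},\qquad\pi_\Lambda(h_x\ge n,\,h_y\ge n)\le Ce^{-5\beta n}.
\]
\end{lemma}

\begin{proof}
Let $\chi=\sum_x\pi(h_0h_x)$. Given $A\subset D_1$, the field on $A$ is symmetric about $1$. By Chebyshev's inequality, $\pi_\Lambda(A\subset D_1)\le2\pi_\Lambda(\sum_Ah_x\ge|A|)\le2\chi/|A|$. Iterating,
\begin{equation}\label{eq:set}
\pi_\Lambda(h\ge k\text{ on }A)\le(2\chi/|A|)^k .
\end{equation}
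Fix $s$ with $2\chi/s\le e^{-6\beta}$. Let $I$ be $\{x\}$ or $\{x,y\}$, and put $\kappa=4$ or $\kappa=5$ respectively. Suppose $h\ge n$ on $I$. Let $U_j$ be the union of the components of $\{h\ge j\}$ that meet $I$. Let $k$ be the least $j\ge0$ such that $|U_{j+1}|<s$ or $j=n$.

If $k\ge1$, then $h\ge k$ on one of boundedly many sets of size $s$ near $I$. If $k<n$, subtract $\psi=(h-k)\one_{U_{k+1}}$ from $h$. This preserves $\{h\ge k\}$, and it lowers the energy by exactly $\beta\|\nabla\psi\|_1$.

The level sets of $\psi$ lie within distance $s$ of $I$, and at least $n-k$ of them contain $I$. Every set containing $I$ has perimeter larger than $\kappa$, except for $\{x\}$ itself when $\kappa=4$. Summing over the multiplicities of the boundedly many possible level sets gives $\sum_\psi e^{-\beta\|\nabla\psi\|_1}\le Ce^{-\kappa\beta(n-k)}$. By~\eqref{eq:set},
\[
\pi_\Lambda(h\ge n\text{ on }I)\le C\sum_{k=0}^ne^{-6\beta k}e^{-\kappa\beta(n-k)}\le Ce^{-\kappa\beta n}.
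\]
Raising one site by one unit shows that $p_{n+1}\ge e^{-4\beta}p_n$. So $\lambda^np_n$ is nondecreasing and bounded.
\end{proof}

Put $F_n(A)=\pi_A(h\ge-n)$ and $\nu_n(A)=\sum_{x\in A}\pi_A(h_x<-n)$. By FKG,
\begin{equation}\label{eq:floorlow}
F_n(A)\ge\prod_{x\in A}\pi_A(h_x\ge-n)\ge e^{-C|A|/N_n}.
\end{equation}

\begin{lemma}\label{lem:floor}
Let $n\asymp\log L$ and $N=N_n$. Let $R$ be a rectangle with sides between $N^{1/10}$ and $L$ and with height $o(N)$. Uniformly over $A\subset R$,
\[
\log F_n(A)=-\nu_n(A)+o(|R|/N).
\]
\end{lemma}

\begin{proof}
The lower bound is~\eqref{eq:floorlow}. For the upper bound, reveal the clusters that meet a square grid of mesh $\lfloor N^{1/10}\rfloor$. The remaining set $A'$ splits into independent components of at most $N^{1/5}$ sites. In each of them apply Bonferroni's inequality and Lemma~\ref{lem:spike}. Since $N^{1/5}N^{-5/4}=o(1/N)$, we get $\log F_n(A')\le-\nu_n(A')+o(|R|/N)$.

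By~\eqref{eq:mix}, $\nu_n(A)-\nu_n(A')$ is at most $o(|R|/N)$ plus $C/N$ times the number of sites of $R$ within distance $r$ of the revealed clusters. Clusters of diameter less than $r$ account for $o(|R|)$ such sites. A larger cluster $\cC$ accounts for $o(N)\diam\cC$ sites, by the bound on the height of $R$. Averaging with~\eqref{eq:moment} for $K=r$ completes the proof.
\end{proof}

Suppose that $A\setminus V$ is the disjoint union of $A^-$ and $A^+$. Let $e$ be the number of sites within distance $r$ of $V$, plus the number of sites of $A^+$ within distance $r$ of $A^c$. Since $\pi(h_0<-(n-1))-\pi(h_0<-n)=1/N_n$, Lemma~\ref{lem:floor} and~\eqref{eq:mix} give the area tilt:
\begin{equation}\label{eq:area}
\log\frac{F_{n-1}(A^-)F_n(A^+)}{F_{n-1}(A)}=\frac{|A^+|+O(e)+o(|R|)}{N_n}.
\end{equation}

\subsection{The step free energy}
Let $j$ be a finitely supported antisymmetric integer function on oriented edges, and let $\nabla f(x,y)=f_x-f_y$. Summing over integer functions $f$ that vanish off $\Lambda$, set
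\[
\Phi_\Lambda(j)=\sum_fe^{-\beta\|\nabla f+j\|_1}\Big/\sum_fe^{-\beta\|\nabla f\|_1}.
\]
For an oriented path $\gamma$ in the dual lattice, let $j_\gamma$ be the unit flow along it: $j_\gamma(x,y)=1$ when $\gamma$ crosses $xy$ with $x$ on its left.

\begin{lemma}\label{lem:ginibre}
$\Phi_\Lambda(j)$ increases with $\Lambda$. If $\Lambda$ is a rectangle, and $\gamma$ runs from $\zeta$ to $\zeta'$ crossing only edges that meet $\Lambda$, then $\Phi_\Lambda(\zeta,\zeta'):=\Phi_\Lambda(j_\gamma)$ depends only on the endpoints, and $\Phi_\Lambda(\zeta,\zeta'')\ge\Phi_\Lambda(\zeta,\zeta')\Phi_\Lambda(\zeta',\zeta'')$.
\end{lemma}

\begin{proof}
This is the usual duality with a circle-valued model (see~\cite{FS,EL}). We have
\[
\sum_{k\in\Z}e^{-\beta|k|}e^{ik\theta}=(1-e^{-2\beta})\exp\Big(2\sum_{m\ge1}\frac{e^{-\beta m}}m\cos m\theta\Big)=:\mathsf P(\theta).
\]
By Fourier inversion, $\Phi_\Lambda(j)=\langle\cos(j\cdot\theta)\rangle$. Here the edge angles $\theta_e$ have density proportional to $\prod_e\mathsf P(\theta_e)$, conditioned on $\dv\theta(x)=0$ for $x\in\Lambda$. Each constraint is the limit as $t\to\infty$ of a factor $e^{t\cos\dv\theta(x)}$. Ginibre's inequality~\cite{Gin} states that cosines of integer combinations of the angles are nonnegatively correlated whenever the log-density is a positive combination of such cosines. This proves the monotonicity.

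In a rectangle, $\theta$ is the gradient of spins $\vartheta$ on the dual vertices, and $\Phi_\Lambda(\zeta,\zeta'')=\langle\cos(\vartheta_\zeta-\vartheta_{\zeta''})\rangle$. Fix $\vartheta_{\zeta'}=0$. By Ginibre's inequality, $\langle\cos\vartheta_\zeta\cos\vartheta_{\zeta''}\rangle\ge\langle\cos\vartheta_\zeta\rangle\langle\cos\vartheta_{\zeta''}\rangle$. Given $|\vartheta|$, the signs form a ferromagnetic Ising model, because $\mathsf P$ increases with $\cos\theta$. So $\langle\sin\vartheta_\zeta\sin\vartheta_{\zeta''}\rangle\ge0$. Adding the two bounds completes the proof.
\end{proof}

Define $\Phi_\Lambda$ for infinite $\Lambda$ by monotone limits, and let $G(\zeta'-\zeta)=\Phi_{\Z^2}(\zeta,\zeta')$. By supermultiplicativity and the lattice symmetries, $\tau=-\lim_\ell\ell^{-1}\log G((\ell,0))$ exists, and
\begin{equation}\label{eq:tau}
G(x)\le e^{-\tau|x|}.
\end{equation}
Conversely, let $\Lambda=\{1,\dots,\ell\}\times\{1,2,\dots\}$ and let $\gamma$ run along its bottom side. Then
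\begin{equation}\label{eq:taulow}
\Phi_\Lambda(j_\gamma)\ge e^{-\tau\ell-o(\ell)}.
\end{equation}
To see this, fix $\epsilon$, a large $K$, and a box in which the correlation at horizontal distance $K$ is at least $e^{-(\tau+\epsilon)K}$. Chain translates of this box using Lemma~\ref{lem:ginibre}, and reach the two corners by boundedly many unit steps, each of correlation at least $e^{-\beta}$.

\begin{lemma}\label{lem:tau}
We have $p_1<p_0$ and $\tau>0$.
\end{lemma}

\begin{proof}
The sequence $p_k/p_0=\Phi_{\Z^2\setminus\{0\}}(k\nabla\one_{\{0\}})$, $k\in\Z$, is positive definite by the above representation. If $p_1=p_0$ it would be constant, which is impossible. So $p_1<p_0$. Fix $p\in(p_1,p_0)$ and a large integer $m$.

Let $A_k=\{m,2m,\dots,km\}\times\{0\}$. Let $b_k$ be the supremum of $\pi_\Lambda(h\equiv1\text{ on }A_k)$ over $\Lambda\supset\{x_1\ge m/2\}$, with $b_k=1$ for $k\le0$. Revealing the cluster of the first site gives
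\[
b_k\le(p_1+Ce^{-cm})\,b_{k-1}+\sum_{i\ge1}Ce^{-cim}\,b_{k-i-1}.
\]
For large $m$, induction yields $b_k\le p^k$.

Let $U=\{1,\dots,km\}\times\{0\}$. Shrink $\Z^2\setminus A_k$ to the two half-strips above and below $U$. By~\eqref{eq:zero}, Lemma~\ref{lem:ginibre} and~\eqref{eq:taulow},
\[
\Big(\frac p{p_0}\Big)^k\ge\frac{\pi(h\equiv1\text{ on }A_k)}{\pi(h\equiv0\text{ on }A_k)}=\Phi_{\Z^2\setminus A_k}(\nabla\one_U)\ge e^{-2\tau km-o(k)} .
\]
Hence $\tau>0$.
\end{proof}

\section{A single step}\label{sec:step}

\subsection{Contours}
Orient the dual edges that separate $\{h\ge1\}$ from $\{h\le0\}$ so that the higher site is on the left. They are linked into \emph{contours} by the following rule. Let $d_0$ be the site to the right of the current edge, and let $d_0,\dots,d_3$ be the sites around its head in counterclockwise order. The next edge crosses $d_{i-1}d_i$, where $i$ is the least index with $h(d_i)\ge1$. We put $d_0,\dots,d_{i-1}$ in a set $\Delta^-$ and $d_i$ in a set $\Delta^+$, and write $\Delta=\Delta^+\cup\Delta^-$.

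With its corners rounded, a contour is a simple curve with $\Delta^+$ on its left and the connected set $\Delta^-$ on its right. We consider two settings.

\emph{Closed contours.} Here $\Lambda$ is finite and hole-free, and $g=0$. We let $\Gamma$ be a family of external contours, that is, outer boundaries of outermost $*$-components of $\{h\ge1\}$. Let $U\subset\Lambda$ be the union of their interiors.

\emph{Dobrushin domains.} Here $\Lambda\subset\bS=\{1,\dots,\ell\}\times\Z$ and $g$ takes values in $\{0,1\}$. It equals $\one_{\{x_2>y\}}$ to the left of $\bS$ and $\one_{\{x_2>y'\}}$ to the right of $\bS$, and it is $1$ far above and $0$ far below. Every site off $\Lambda$ is joined to $\bS^c$ by a path off $\Lambda$ on which $g$ is constant. We let $\Gamma$ be the open contour from the left \emph{tip} $(\frac12,y+\frac12)$ to the right tip $(\ell+\frac12,y'+\frac12)$. It is continued by two horizontal rays, which do not count in its length $|\Gamma|$. Let $U$ be the region above it.

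In both settings $f=h-\one_U$ vanishes off $\Lambda$ and lies in the event
\[
A_\Gamma=\{f\ge0\text{ on }\Delta^+,\ f\le0\text{ on }\Delta^-\},
\]
and the energy of $h$ exceeds that of $f$ by $\beta|\Gamma|$. Put $q_\Lambda(\Gamma)=e^{-\beta|\Gamma|}\pi_\Lambda(A_\Gamma)$. In the first setting, $q_\Lambda(\Gamma)$ bounds the probability that $\Gamma$ consists of external contours. In the second, $\Gamma$ has law $q_\Lambda/G_\Lambda$, where
\begin{equation}\label{eq:G}
G_\Lambda=Z_\Lambda^g/Z_\Lambda^0=\Phi_\Lambda(j_\Gamma)\le e^{-\tau(\ell\vee|y'-y|)}.
\end{equation}
Here energies are summed over the edges that meet $\bS$, and $\Gamma$ is any possible contour. Infinite Dobrushin domains are limits of their vertical truncations; the next lemma provides the tightness needed to pass to the limit.

Fix a large even $K$. The \emph{skeleton} $\zeta_0,\dots,\zeta_J$ of a contour is defined by letting $\zeta_{i+1}$ be the first vertex after $\zeta_i$ at distance $K$ from it. For an open contour, $\zeta_0$ is the left tip. A closed contour, of diameter at least $30K$, is started from a canonical edge, and $\zeta_0$ is its first vertex at distance $10K$ from the start.

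\begin{lemma}\label{lem:skeleton}
In both settings, the sum of $q_\Lambda(\Gamma)$ over all $\Gamma$ with prescribed skeletons is at most the product, over the contours, of $C_Ke^{-\tau KJ}$.
\end{lemma}

\begin{proof}
Cut the contours at the skeleton points and go through the segments in order. After each segment, reveal the clusters of $f$ that meet its part of $\Delta$. The segments before $\zeta_0$ and after $\zeta_J$ have at most $C_K$ possible shapes.

Fix the past up to some $\zeta_i$, and let $\Lambda'$ be the unrevealed set. Call a segment $\gamma$ from $\zeta_i$ to $\zeta_{i+1}$ admissible if it is consistent with this past, including the revealed values. By Lemma~\ref{lem:ginibre} and~\eqref{eq:tau}, it suffices to show, for one fixed admissible $\gamma_0$, that
\begin{equation}\label{eq:segment}
\sum_{\gamma\text{ admissible}}e^{-\beta|\gamma|}\pi_{\Lambda'}(A_\gamma)\le\Phi_{\Lambda'}(j_{\gamma_0}).
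\end{equation}
To a pair $(\gamma,f)$, where $f\in A_\gamma$ vanishes off $\Lambda'$, assign $\eta=\nabla f+j_\gamma$. Then $\|\eta\|_1=\|\nabla f\|_1+|\gamma|$. We check that $\eta$ occurs in the sum defining $\Phi_{\Lambda'}(j_{\gamma_0})$, and that it determines the pair.

We have $j_\gamma-j_{\gamma_0}=\nabla w$, where the winding number $w$ vanishes outside the box of radius $K$ about $\zeta_i$. No admissible segment crosses any of the following edges: an edge that was crossed earlier, an edge within the earlier part of $\Delta^-$, a revealed open edge, or an edge between sites off $\Lambda$ with equal $g$. Every site off $\Lambda'$ is joined to the outside of the box by such edges. Indeed, each connected piece of the earlier part of $\Delta^-$ is too large to fit in the box (for an open contour it includes the sites below the left ray). So $w=0$ off $\Lambda'$, and $\eta=\nabla(f+w)+j_{\gamma_0}$ has the required form.

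Next put $\tilde h=f+\one_{\Delta^+}$ on $\Delta$. This function is at least $1$ on $\Delta^+$ and at most $0$ on $\Delta^-$. Each edge $d_{m-1}d_m$ examined by the linking rule either lies within $\Delta^-$ or is crossed at that step. In both cases $\eta=\nabla\tilde h$ on it. The first site $d_0$ is off $\Lambda'$, so $\tilde h(d_0)=0$. We can therefore run the linking rule using only $\eta$. This recovers $\gamma$, and then $f$, and proves~\eqref{eq:segment}.
\end{proof}

There are at most $(8K)^J$ skeletons of length $J$ from a given point, and the length of a contour is at most $C_K(J+1)$. Since $\tau>0$, taking $K$ large gives the following.

\begin{corollary}\label{cor:peierls}
Let $\Lambda\subset\Lambda_L$ be hole-free. Under $\pi_\Lambda$, for large $L$:
\begin{enumerate}[(i)]
\item for $k\ge r$, the set $\{h\ge1\}$ contains a $*$-path of diameter $k$ with probability at most $e^{-ck}$, and so does $\{h\le-1\}$;
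\item the external contours of diameter at least $r$ have total length exceeding $t$ with probability at most $2e^{-ct}$.
\end{enumerate}
\end{corollary}

Combining (i) with~\eqref{eq:mix}, we get for every $\Lambda$, hole-free or not,
\begin{equation}\label{eq:bulk}
\pi_\Lambda(x\in\cL_0\cup\cP_1)\le Ce^{-cr}\qquad\text{whenever }B_{2r}(x)\subset\Lambda .
\end{equation}

\subsection{Polymers and cuts}
In a Dobrushin domain, the \emph{polymer} $S$ consists of $\Gamma$ and the clusters of $f$ that meet $\Delta$, with their heights and open edges. Let $V\supset\Delta\cap\bS$ be its set of sites in $\bS$. Its weight is
\begin{equation}\label{eq:polymer}
q_\Lambda(S)=w(S)\,\pi_\Lambda(h\equiv0\text{ on }V),
\end{equation}
where $w(S)$ is $e^{-\beta|\Gamma|}$ times the factors of~\eqref{eq:rc} on $V$. Given $S$, the field $f$ has law $\pi_{\Lambda\setminus V}$ off $V$.

We expand the last factor in~\eqref{eq:polymer} into local positive terms. For $x\in V\cap\Lambda$, let $A_x$ be $\Lambda$ minus the sites of $V$ that precede $x$ in lexicographic order. The factor equals $\prod_x\pi_{A_x}(h_x=0)$. By~\eqref{eq:zero}, the numbers $\pi_{A_x\cup B_k(x)^c}(h_x=0)$ increase in $k\ge0$, from $p_0$ to $\pi_{A_x}(h_x=0)$. Taking differences and using~\eqref{eq:mix},
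\[
\pi_{A_x}(h_x=0)=\sum_{k\ge0}\delta_k(x),\qquad\delta_0(x)=p_0,\qquad0\le\delta_k(x)\le Ce^{-ck},
\]
where $\delta_k(x)$ depends only on $A_x\cap B_k(x)$.

A \emph{decorated polymer} carries a ball $B_{k_x}(x)$ at each $x\in V\cap\Lambda$, and has weight $w(S)\prod_x\delta_{k_x}(x)$. Given $S$, the radii are independent with uniform exponential tails.

Suppose that $\Lambda\supset\{s<x_1\le\ell-s\}$ for some $s\ge0$. An integer $t\in(s,\ell-s)$ is a \emph{cut} if two conditions hold. First, $V$ meets the columns $t,t+1$ exactly in a $2\times2$ square, on which $f=0$. Second, no ball meets both $\{x_1\le t\}$ and $\{x_1>t\}$. At a cut, $\Gamma$ passes straight through the square. The weight is then the product of the weights of the two parts, which can be chosen independently.

\begin{lemma}\label{lem:gap}
Uniformly over such domains, the decorated polymers with no cut and with $\diam V=d$ have total weight at most $Ce^{Cs}e^{-\tau\ell-cd}$.
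\end{lemma}

\begin{proof}
The clusters of $S$ below $\Gamma$ are nonpositive clusters of $h$, and those above it are nonnegative clusters of $h-1$. Since $\pi_\Lambda^0\preceq\pi_\Lambda^g\preceq\pi_\Lambda^1$, the open edges of each kind are stochastically dominated by $\omega$ under $\pi_\Lambda$.

Suppose first that $d\ge C_1\ell$, with $C_1$ large. Then either $\diam\Gamma\ge d/4$, or a cluster of diameter at least $d/4$ lies within distance $d$ of the left tip. Lemma~\ref{lem:skeleton} bounds the weight in the first case. The cluster tail and~\eqref{eq:G} bound it in the second. It therefore suffices to bound the weight of all decorated polymers with no cut by $e^{-(\tau+c)\ell}$, for $\ell\ge C(s+1)$. We fix a small $\epsilon$ and then a large $K$.

\emph{Step 1: typical polymers.} By Lemma~\ref{lem:skeleton}, we may discard skeletons with $KJ>(1+\epsilon)\ell$. At most $(8K)^{3\ell/K}$ skeletons remain, and for each of them $\Delta$ lies in a fixed set of $CK\ell$ sites.

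Call a cluster \emph{big} if its diameter is at least $K$. Call a ball big if $k_x\ge K\vee\diam\cC_x$. The \emph{shadow} of a big object is the set of columns whose distance from it is at most $10^3$ times its diameter.

For a fixed skeleton, the union of the shadows of the big clusters meeting that fixed set increases with the open edges. So by~\eqref{eq:moment} it has more than $\epsilon\ell$ columns with probability at most $2\exp(-c\epsilon\ell+CK\ell e^{-cK})$. The same bound holds for the big balls given $S$, since
\[
\sum_{x\in V}e^{-c(K\vee\diam\cC_x)}\le C|\Delta|e^{-cK/2}.
\]
For large $K$, these bounds beat the number of skeletons. By~\eqref{eq:G}, we may thus assume that the shadows cover at most $2\epsilon\ell$ columns.

\emph{Step 2: necks.} Let $a_i$ be the abscissa of $\zeta_i$. The numbers $K-(a_{i+1}-a_i)$ are nonnegative, with sum at most $\epsilon\ell+K$. By the maximal inequality for averages, all but $C\epsilon\ell/K$ indices $i$ satisfy
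\begin{equation}\label{eq:regular}
\frac{a_m-a_i}{m-i}\ge\frac K2\qquad\text{for all }m\ne i .
\end{equation}
Call such a $\zeta_i$ a \emph{neck} if it lies in no shadow and is at distance at least $s+100K$ from the sides of $\bS$. There are $m_0\ge c_K\ell$ necks at mutual horizontal distance at least $100K$, and we fix such a collection for each polymer.

\emph{Step 3: creating a cut.} Let $\zeta_i$ be a neck. By~\eqref{eq:regular}, the part of $\Gamma$ within horizontal distance $4K$ of $\zeta_i$ lies within distance $11K$ of it. Make three changes.
\begin{itemize}
\item Replace $\Gamma$, between its first visit to the abscissa $a_i-K$ and its last visit to $a_i+K$, by two horizontal segments and a vertical segment at $a_i+K/2$.
\item Erase the clusters that come within distance $12K$ of $\zeta_i$, keeping only the sites of the new $\Delta$, with $f=0$.
\item Set all radii within distance $15K$ of $\zeta_i$ to zero.
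\end{itemize}
The result is a decorated polymer with a cut at $a_i-\frac12$. All clusters and balls involved are small, so the factors of the weight at sites beyond distance $15K$ do not change. The new factors within that distance have product at least $c_K$. The old ones sum to at most $C_K$ over all possibilities, since~\eqref{eq:rc} is summable on a finite set. No cut is created beyond horizontal distance $20K$.

\emph{Step 4: counting.} Make these changes at any $\lceil\delta m_0\rceil$ of the $m_0$ necks. The original polymer had no cut. So the cuts of the image determine the modified necks, up to $C_K$ choices each. Hence the total weight $\mathsf w$ of the polymers under consideration satisfies
\[
\binom{m_0}{\lceil\delta m_0\rceil}\mathsf w\le C_K^{\lceil\delta m_0\rceil}G_\Lambda .
\]
For small $\delta$, this and~\eqref{eq:G} give $\mathsf w\le e^{-(\tau+c)\ell}$.
\end{proof}

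\subsection{The effective random walk}\label{sec:walk}
Let $\Lambda\subset R$ be a rough rectangle of length $\ell$, with boundary condition $g_v$. Translate it so that $v=0$ and $R\subset\bS$. We remove its top and bottom as follows. Let $\Lambda'$ be $\bS$ minus those sites of $R\setminus\Lambda$ that are joined to $\bS^c$, through $R\setminus\Lambda$, by a path of diameter at most $30r$ on which $g_v$ is constant.

Then $\Lambda'\supset\Lambda$ is a Dobrushin domain as in Lemma~\ref{lem:gap}, with $s=30r$. Inside $R$ it agrees with $\Lambda$, except within distance $30r$ of the top and bottom. Let $P'$ be the law of the polymer in $\Lambda'$. Let $Y(t)$ be the height of the lowest site of $V$ in column $t$, interpolated linearly.

\begin{proposition}\label{prop:walk}
There is $\sigma>0$ such that the following holds under $P'$ as $L\to\infty$, uniformly in $\Lambda$, when $L^c\le\ell\le L$ and $\sqrt\ell\le y=o(\ell)$.
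\begin{enumerate}[(i)]
\item Fix $\epsilon>0$. With probability at least $1-e^{-c\epsilon y}$, the set $V$ is within vertical distance $\epsilon y$ of $Y$, and at most $C\epsilon y\ell$ sites are within distance $r$ of $V$.
\item $Y(\ell\,\cdot)/(\sigma\sqrt\ell)$ converges in law to a standard Brownian bridge on $[0,1]$.
\item If $y/\sqrt\ell\to\infty$, then $Y(\ell\,\cdot)/y$ satisfies a large deviation principle in $C[0,1]$ with speed $y^2/\ell$ and rate $\int_0^1\varphi'^2/(2\sigma^2)$, restricted to $\varphi(0)=\varphi(1)=0$.
\item Let $n\asymp\log L$ satisfy $\ell e^{-3\beta n}=o(y^2/\ell)$. Then (ii), with $y=\sqrt\ell$, and (iii) remain true for the restriction of $P'$ to $\{\max_V|f|<n\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The cuts split a decorated polymer into a left piece, middle pieces and a right piece. Multiply the weight of each piece by $e^{\tau\cdot\text{length}}$. A piece is a decorated polymer with no cut in its own slab, with the same weight. By Lemma~\ref{lem:gap}, middle pieces of diameter $d$ have total weight at most $Ce^{-cd}$, and end pieces have total weight at most $Ce^{Cs-cd}$. The weights of middle pieces are translation invariant and do not depend on $\Lambda$.

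Take first the straight strip $\bS$ with $y=0$, and sum over $y'$. By~\eqref{eq:taulow} and~\eqref{eq:G}, $e^{\tau\ell}\sum_{y'}G_{\bS}=e^{o(\ell)}$. The generating function of this sequence in $\ell$ is $\mathsf N+\mathsf L\mathsf R/(1-\mathsf M)$. Here $\mathsf N,\mathsf L,\mathsf R,\mathsf M$ correspond to polymers with no cut and to left, right and middle pieces, and all four converge beyond radius $1$. Therefore $\mathsf M(1)=1$.

So the middle pieces form a probability distribution with exponential tails. Let $\xi=(\xi_1,\xi_2)$ be the displacement of a piece. Since $G_{\bS}$ is even in $y'$, the law of large numbers forces $\E\xi_2=0$. The support of $\xi$ contains $(1,0)$ and points $(m,\pm1)$, so it generates $\Z^2$. Put $\sigma^2=\E\xi_2^2/\E\xi_1$.

Let $u(\ell,x)$ be the probability that the walk with steps $\xi$ visits $(\ell,x)$. For small $\theta$, tilt the step law by $e^{\theta\xi_2-\kappa\xi_1}$, where $\kappa=\sigma^2\theta^2/2+O(\theta^3)$ normalizes it. The local renewal theorem for the tilted laws (see~\cite{NS,Stam,CIV}) gives, for $x=o(\ell)$,
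\[
u(\ell,x)=\frac{1+o(1)}{\E\xi_1\sqrt{2\pi\sigma^2\ell}}\exp\Big(-(1+o(1))\frac{x^2}{2\sigma^2\ell}\Big),
\]
as well as $u(\ell,x)\le C\ell^{-1/2}e^{-c\min(x^2/\ell,|x|)}$ for all $x$. These estimates yield the finite-dimensional forms of (ii) and (iii) for the bridge of the walk. The first two thirds of the bridge have bounded density with respect to the free walk, and so do the last two thirds. Tightness and exponential tightness thus follow from the maximal inequality for the free walk (cf.~\cite{GI}).

Now return to $\Lambda'$. Consider the configuration equal to $\one_{\{x_2>0\}}$ on $\Lambda'$. Its contour, with $f=0$ and zero radii, provides end pieces of weight at least $e^{-Cr^2}$. Hence $e^{\tau\ell}G_{\Lambda'}\ge e^{-Cr^2}$. It follows that some piece has diameter at least $d$ with probability at most $e^{Cr^2-cd}$, and that the diameters sum to more than $C\ell$ with probability at most $e^{Cr^2-\ell}$. This proves (i), and it shows that the end pieces are negligible in (ii) and (iii). Given the end pieces, the middle pieces form a bridge of the walk. This proves (ii) and (iii).

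For (iv), use $\pi^0\preceq\pi^g\preceq\pi^1$ and Lemma~\ref{lem:spike}. The end pieces lie within distance $r^3$ of the tips w.o.p., so $|f|<n$ on them with probability tending to one. By the same bounds in a slab and~\eqref{eq:G}, the middle pieces with $\max|f|\ge n$ have mass at most $Cn^8e^{-4\beta n}+Ce^{-cn^2}$. Discarding them changes the total mass and the mean of the step law by $O(e^{-3\beta n})$. Over at most $\ell$ steps, this costs a factor $e^{-o(y^2/\ell)}$ and produces a drift $o(y)$. The estimates above are uniform under this vanishing perturbation, so the lower bounds in (ii) and (iii) persist. The upper bounds are inherited.
\end{proof}

Finally, let $\tilde\Lambda\subset\Lambda'$ be a Dobrushin domain whose boundary condition extends that of $\Lambda'$. By Lemma~\ref{lem:ginibre}, and by~\eqref{eq:zero} and~\eqref{eq:polymer},
\begin{equation}\label{eq:restrict}
G_{\tilde\Lambda}\le G_{\Lambda'},\qquad\text{while}\qquad q_{\tilde\Lambda}(S)\ge q_{\Lambda'}(S)\quad\text{if }V\cap(\Lambda'\setminus\tilde\Lambda)=\emptyset .
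\end{equation}
So the polymer law in $\tilde\Lambda$ is at least $P'$ on every polymer that avoids $\Lambda'\setminus\tilde\Lambda$.

\section{Proof of Proposition~\ref{prop:window}}\label{sec:window}

We prove (i) by exploring from below. Throughout, sets and functions are viewed in scaled coordinates.

\subsection{One step above an arbitrary boundary}
Fix $i$ and put $m=n-i+1$. Let $\Lambda_i'$ be the strip domain associated with $(\Lambda,g_{v_i})$. Let $\Xi\subset\Lambda$ be a set each of whose sites is joined, through $\Xi$, to $\{g_{v_i}=0\}$. Then $\tilde\Lambda=\Lambda\setminus\Xi$ is a Dobrushin domain, with boundary condition $\tilde g$ equal to $0$ on $\Xi$ and to $g_{v_i}$ off $\Lambda$.

For a continuous $\varphi:[-T,T]\to[b,b')$, write $\Xi\to\varphi$ if the union of $\Xi$ and the bottom row of $R$ converges in the Hausdorff metric to $\{(t,x):b\le x\le\varphi(t)\}$. Let $B$ be a Brownian bridge on $[-T,T]$ from $\alpha_i$ to $\alpha_i$.

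\begin{lemma}\label{lem:nopin}
Suppose that $\Xi\to\varphi$ and $\varphi(\pm T)<\alpha_i$. Then the measure $q_{\tilde\Lambda}/G_{\Lambda_i'}$ differs by $o(1)$ in total variation from the restriction of $P'$ to the polymers that avoid $\Lambda_i'\setminus\tilde\Lambda$. The law of $Y$ under it converges to the law of $B$ restricted to $\{\varphi<B<b'\}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:restrict}, the measure dominates that restriction. By Proposition~\ref{prop:walk}, every limit point of the law of $Y$ under that restriction dominates the claimed limit. So it suffices to bound the total mass:
\begin{equation}\label{eq:mass}
\limsup G_{\tilde\Lambda}/G_{\Lambda_i'}\le\P(\varphi<B<b').
\end{equation}
Fix distinct points $w_1,\dots,w_J$ in the open set
\[
\mathcal O=\{(t,x):|t|<T,\ x<\varphi(t)\text{ or }x>b'\}.
\]
Choose a set $I\subset\Lambda_i'\setminus\tilde\Lambda$ of $J$ sites that converge to them. Lemma~\ref{lem:ginibre} lets us release all other sites of $\Lambda_i'\setminus\tilde\Lambda$:
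\[
\frac{G_{\tilde\Lambda}}{G_{\Lambda_i'}}\le\frac1{G_{\Lambda_i'}}\cdot\frac{Z^{\tilde g}_{\Lambda_i'\setminus I}}{Z^0_{\Lambda_i'\setminus I}}=\frac{\pi^{\tilde g}_{\Lambda_i'}(h=\tilde g\text{ on }I)}{\pi_{\Lambda_i'}(h=0\text{ on }I)} .
\]
The denominator tends to $p_0^J$, by~\eqref{eq:mix} applied successively at the sites of $I$.

In the numerator, condition on the polymer. With probability tending to one it is far from $I$, and then the values of $f$ on $I$ are asymptotically independent with law $(p_k)$. At a site, the condition $h=\tilde g$ reads $f=0$ if the polymer passes on the side prescribed by $\tilde g$, and $f=\pm1$ otherwise. So the ratio tends to
\[
\E\big[(p_1/p_0)^{\#\{j:\ B\text{ passes on the wrong side of }w_j\}}\big].
\]
Let the $w_j$ run through a dense sequence in $\mathcal O$. Since $p_1<p_0$, the expectation decreases to $\P(\varphi\le B\le b')$ as $J\to\infty$.

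This probability equals $\P(\varphi<B<b')$. Indeed, write $B$ as a Gaussian multiple of the tent function plus an independent process. Given the latter, each boundary is touched without being crossed for at most one value of the Gaussian coefficient. This proves~\eqref{eq:mass}.
\end{proof}

We now add the wall, and write $\bar Z$ for partition functions that include it. Let $\tilde\Lambda^\pm$ be the parts of $\tilde\Lambda\setminus V$ above and below the contour. A polymer that respects the wall contributes
\[
q_{\tilde\Lambda}(S)\,\frac{F_{m-1}(\tilde\Lambda^-)F_m(\tilde\Lambda^+)}{F_{m-1}(\tilde\Lambda)}
\]
to $\bar Z_{\tilde\Lambda}^{m-1+\tilde g}/\bar Z_{\tilde\Lambda}^{m-1}$. As $|R|=O(N)$, the fraction is bounded, by~\eqref{eq:floorlow}. One unit of scaled area contains $\sigma N$ sites, and $N/N_m\to\lambda^{i-1}$. By Lemma~\ref{lem:nopin}, \eqref{eq:area} and Proposition~\ref{prop:walk}(i),(iv), these contributions, divided by $G_{\Lambda_i'}$, converge to the measure
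\begin{equation}\label{eq:kernel}
\mathsf K_i(\varphi,dB)=\one_{\{\varphi<B<b'\}}\exp\Big(\sigma\lambda^{i-1}\int_{-T}^T(b'-B)\Big)\,\P(dB).
\end{equation}
For arbitrary $\Xi$, their total mass divided by $G_{\Lambda_i'}$ is bounded by a constant, by~\eqref{eq:restrict}.

Next, sample $h\sim\bpi_{\tilde\Lambda}^{m-1+\tilde g}$ and explore it up to level $m$. Let $\Xi'$ be the union of $\Xi$ and the newly explored set. We claim that, jointly with the convergence of $Y$ to a curve $B$ with law proportional to~\eqref{eq:kernel},
\begin{equation}\label{eq:fill}
\Xi'\to B .
\end{equation}
The new sites are joined to the lower boundary within $\{h<m\}$, so they lie below the contour. Conversely, fix a closed disc strictly between $\varphi$ and $b'$, inside $\{|t|<T\}$, and consider the density of $\{h\ge m\}$ in it. If the disc misses $\Xi'$, then given the exploration this density converges in probability to $\pi(h_0\ge0)>\frac12$. If the disc lies below $V$, then given the polymer it converges to $\pi(h_0\ge1)<\frac12$. Both limits follow from~\eqref{eq:mix} and Chebyshev's inequality, since the wall is a conditioning on an event of probability at least $c$. So the two alternatives occur together with vanishing probability. Using finitely many small discs gives~\eqref{eq:fill}.

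\subsection{Several steps}
Let $g^{(i)}$ equal $n-i$ on $\Xi$ and $g\vee(n-i)$ off $\Lambda$; it has $i$ steps. Put
\[
Q_i(\Xi)=\bar Z_{\Lambda\setminus\Xi}^{g^{(i)}}\Big/\Big(\bar Z_{\Lambda\setminus\Xi}^{\,n-i}\prod_{j\le i}G_{\Lambda_j'}\Big),\qquad Q_0=1 .
\]
Apply~\eqref{eq:explore} at level $m=n-i+1$, once to $g^{(i)}$ and once to $g^{(i)}\wedge m=m-1+\tilde g$. The weights $W$ are the same in the two cases. Hence the law of $\Xi'$ under $\bpi_{\Lambda\setminus\Xi}^{g^{(i)}}$ is its one-step law reweighted by $Q_{i-1}(\Xi')$, and
\[
Q_i(\Xi)=\frac{\bar Z_{\tilde\Lambda}^{m-1+\tilde g}}{G_{\Lambda_i'}\bar Z_{\tilde\Lambda}^{m-1}}\;\bpi_{\tilde\Lambda}^{m-1+\tilde g}\big[Q_{i-1}(\Xi')\big].
\]
By induction, the $Q_i$ are uniformly bounded. By~\eqref{eq:kernel}, \eqref{eq:fill}, Skorokhod's representation and bounded convergence, a second induction shows that whenever $\Xi\to\varphi$ with $\varphi(\pm T)<\alpha_i$,
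\[
Q_i(\Xi)\to\int\mathsf K_i(\varphi,dX_i)\,\mathsf K_{i-1}(X_i,dX_{i-1})\cdots\mathsf K_1(X_2,dX_1).
\]
The same induction applies with bounded continuous functions of the successive explored sets inserted.

Start from $i=k$, $\Xi=\emptyset$ and $\varphi\equiv b$. We conclude that under $\bpi_\Lambda^g$, the sets explored up to the levels $n-k+1,\dots,n$ converge jointly in law to the regions below $X_k,\dots,X_1$. Indeed, the normalized product of the kernels~\eqref{eq:kernel} is the law of $X$.

After the exploration up to level $n-i+1$, the remaining field has boundary values at least $n-i+1$. By~\eqref{eq:bulk}, w.o.p.\ every site of $\cL_{n-i+1}\cap R^\circ$ is within distance $2r$ of the explored set. This proves (i). The uniformity in $\Lambda$ holds because the sequence of domains was arbitrary.

For (ii), exchange the roles of the top and the bottom. We explore down to the levels $n-1,\dots,n-k$, and normalize by the flat partition function at the upper level of the current step. Lemma~\ref{lem:nopin} and its proof are unchanged, with $\Xi$ attached to the top. In~\eqref{eq:area} the denominator becomes $F_n(A)$, and $|A^+|$ becomes $-|A^-|$. So the exponent in~\eqref{eq:kernel} becomes $-\sigma\lambda^{i-1}\int(B-b)$, which leads to the same law of $X$. After the exploration down to level $n-i$, the remaining field has boundary values at most $n-i$. Now~\eqref{eq:bulk} and~\eqref{eq:floorlow} exclude $\cP_{n-i+1}$ away from the explored set. \qed

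\section{Proof of Proposition~\ref{prop:apriori}}\label{sec:apriori}

Put $j_0=\lfloor H/10\rfloor$. The levels $n$ in this section satisfy $j_0\le n\le H+O(1)$.

\subsection{Pushing a level line towards the side}

\begin{lemma}\label{lem:crude}
There is $C_0$ such that under $\P_L$, w.o.p., no site at distance at least $C_0N_n$ from $\Lambda_L^c$ belongs to $\cL_n$.
\end{lemma}

\begin{proof}
By monotonicity in the domain, it suffices to consider the center of a box $B$ of radius $\varrho=\lfloor C_0N_n\rfloor-1$ under $\bpi_B^{\,0}$. We begin with the shift argument of~\cite{BEF,CLMST14}.

Suppose that $\#\{h\le k\}\ge t$. Raise $h$ by one on $B$, at a cost $e^{-C\varrho}$. The new configuration has no zero in $B$, yet on one of the two sublattices at least $t/2$ sites have $h\le k+1$. Condition on the other sublattice and on this set of sites. Each of them vanishes independently with probability at least $c\lambda^{-k}$. Hence
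\[
\bpi_B^{\,0}\big(\#\{h\le k\}\ge t\big)\le2\exp(C\varrho-ct\lambda^{-k}).
\]
Summing over $k<n$, we get $\sum_B(n-h_x)_+\le C\varrho N_n$ w.o.p. So on the boundary of some concentric square of radius in $[\varrho/2,\varrho]$ we have $\sum(n-h_x)_+\le CN_n$, with $C$ independent of $C_0$.

Fix such a square, and condition on its boundary values. Truncate them at $n$ and remove the wall, which only lowers the field. Raising the boundary values to $n$ then changes probabilities by a factor at most $e^{CN_n}$. By Corollary~\ref{cor:peierls}(i), the set $\{h<n\}$ contains a path of diameter $\varrho/8$ inside the square with probability at most $e^{CN_n-c\varrho}$. For large $C_0$ this remains negligible after a union bound over the squares.

Finally, reveal $h$ outside $B_{\varrho/4}$, on the components of $\{h<n\}$ that meet that region, and on their neighbors. W.o.p.\ the rest contains $B_{\varrho/9}$, and its boundary values are at least $n$. Apply~\eqref{eq:bulk}.
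\end{proof}

\begin{lemma}\label{lem:gadget}
There are $\delta,\eta>0$ and $u_0$ with the following property. Let $n\le n'\le n+O(1)$, $N=N_{n'}$ and $u_0N^{1/3}\le y\le N/u_0$. Let $R$ have length $\ell=\lfloor\delta\sqrt{yN}\rfloor\le L$, height $2y$ and middle height $v$, and let $\Lambda\subset R$ be a rough rectangle. Under $\bpi_\Lambda^{\,n-1+g_v}$, with probability at least
\[
1-\exp(-cy^{3/2}N^{-1/2})-L^{-\omega(1)},
\]
the middle half of the columns of $R$ contains no site of $\cL_n$ at heights in $[v-\eta y,v]$.
\end{lemma}

\begin{proof}
Lowering the wall by $n'-n$ reduces the claim to $n'=n$. Arguing by contradiction, it suffices to treat sequences with $y/N^{1/3}\to\infty$ and $y/N\to0$, and to obtain a constant $c$ that does not depend on the sequence. Take $v=0$ and put $\mathsf s=y^2/\ell$. Then $\mathsf s\to\infty$, $y=o(\ell)$, and $y\ell/N\sim\delta^2\mathsf s$.

Let $\cG$ be the event of Proposition~\ref{prop:walk}(i), intersected with $\{\sup|Y|\le y/2\}$. By Proposition~\ref{prop:walk}, $P'(\cG^c)\le e^{-\mathsf s/(4\sigma^2)}$. By~\eqref{eq:restrict}, this also bounds the total variation distance between $P'$ and the polymer law in $\Lambda$ without the wall. The wall is respected with probability at least $e^{-C\delta^2\mathsf s}$, by~\eqref{eq:floorlow}. So for small $\delta$ these errors remain exponentially small in $\mathsf s$ after conditioning on the wall.

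On $\cG$, by~\eqref{eq:area}, the conditional probability of respecting the wall given $S$ is at most a common factor times
\[
\exp\Big(-\delta^2\mathsf s\Big(\int_0^1\frac{Y(\ell t)}y\,dt+O(\epsilon)\Big)\Big),
\]
with a matching lower bound when $\max_V|f|<n$. The hypothesis of Proposition~\ref{prop:walk}(iv) holds, as $\ell^2/y^2\le N^{2/3}$. The functional
\[
\int_0^1\frac{\varphi'^2}{2\sigma^2}+\delta^2\int_0^1\varphi
\]
has the unique minimizer $\varphi(t)=-\frac12\sigma^2\delta^2t(1-t)$. Put $\eta=\sigma^2\delta^2/32$, so that this minimizer is at most $-3\eta$ on $[\frac14,\frac34]$. Take $\epsilon$ small. By Varadhan's lemma, with probability at least $1-e^{-c\mathsf s}$ the set $V$ lies below $-2\eta y$ over the middle half and its $2r$-neighborhood. Given $S$, the field above $V$ has boundary condition $n$, and~\eqref{eq:bulk} completes the proof.
\end{proof}

\begin{lemma}\label{lem:descent}
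Fix $A$, on which the constants may depend, and let $N=N_n$. Let $I$ be an interval, let $1\le b\le v\le AN$ with $I\times[b,3v]\subset\Lambda_L$, and let $u\ge C$. Let $I'$ be $I$ shortened by $C\sqrt{vN}$ at each end. Outside an event of $\P_L$-probability
\[
C|I|N^{-2/3}e^{-cu^{3/2}}+L^{-\omega(1)},
\]
the following implication holds. If $I\times[b,3v]$ misses $\cL_{n-1}$ and $I\times[v,3v]$ misses $\cL_n$, then $I'\times[b+uN^{1/3},3v]$ misses $\cL_n$.
\end{lemma}

\begin{proof}
Choose $n'-n$ constant with $AN\le N_{n'}/u_0$. Let $y=v-b$. Place rectangles as in Lemma~\ref{lem:gadget}, with middle height $v+10r$, so that their middle halves cover $I$ except for a length $\ell$ at each end. Under the hypothesis, each of them satisfies~\eqref{eq:ring} with $m=n-1$. By~\eqref{eq:compare} and Lemma~\ref{lem:gadget}, we may lower $v$ to $v-\eta y/2$ on the shorter interval.

Repeat this until $y\le uN^{1/3}$. The values of $y$ decrease geometrically. So the lengths lost sum to at most $C\sqrt{vN}$, and the failure probabilities sum to the stated bound.
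\end{proof}

Put
\[
b_j=C_0N_{j_0}+r\sum_{j_0<i\le j}N_i^{1/3},
\]
so that $b_j\le L^{1/3+o(1)}$. Start from Lemma~\ref{lem:crude} at level $j_0$. For $j=j_0+1,j_0+2,\dots$ apply Lemma~\ref{lem:descent} with $b=b_{j-1}$, $v=C_0N_j$ and $u=r$, using Lemma~\ref{lem:crude} again above height $v$. The intervals lose a total length $O(N_j)$ up to level $j$.

Hence there is $M=M(\epsilon)$ such that, with $n_0=H-M$, w.o.p.
\begin{equation}\label{eq:stage1}
[\tfrac\epsilon2L,(1-\tfrac\epsilon2)L]\times[b_j,L/2]\quad\text{misses }\cL_j,\qquad\text{for all }j_0\le j\le n_0 .
\end{equation}

\subsection{The top levels}
Call an external contour of $\{h\ge n\}$ \emph{large} if its diameter is at least $r$.

\begin{lemma}\label{lem:contours}
Fix $n-H$. Under $\P_L$, w.o.p.:
\begin{enumerate}[(i)]
\item no $*$-component of $\{h\ge n\}$ has diameter in $[r,c_0N_n]$, where $c_0>0$ depends only on $\beta$;
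\item the large contours of level $n$ have total length $O(L)$;
\item no site of $\cL_n$ lies inside such a contour at distance more than $3r$ from it.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the hole-free set $D_{n-1}$ of Section~\ref{sec:explore}, and consider $h-(n-1)$ on it. For (ii), the wall is respected with probability $e^{-O(L)}$ by~\eqref{eq:floorlow}, so Corollary~\ref{cor:peierls}(ii) applies.

For (i), fix $x$ and $k\in[r,c_0N_n]$, and reveal the clusters that meet $B_k(x)^c$. A $*$-component of diameter $k$ that contains $x$ is a union of clusters inside $B_k(x)$, so it is untouched. The remaining domain is hole-free and has $O(k^2)$ sites. By Corollary~\ref{cor:peierls}(i) and~\eqref{eq:floorlow}, such a component exists with probability at most $e^{-ck+Ck^2/N_n}\le e^{-ck/2}$.

For (iii), condition on all external contours. Inside them the field has boundary condition $n$, and it is further conditioned only on increasing events. Apply~\eqref{eq:bulk}.
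\end{proof}

Enlarge $M$ so that $c_0N_{n_1}\ge L$, where $n_1=H+M$. Then $\cP_{n_1+1}=\emptyset$ w.o.p. Together with~\eqref{eq:stage1} and~\eqref{eq:dual}, this proves Theorem~\ref{thm:main}(a).

For $i\ge2$, put
\[
\uy_i=\lfloor L^{1-3\cdot4^{-i}}\rfloor,\qquad\oy_i=\lfloor L^{1-4^{-i}}\rfloor .
\]
Then $\oy_i\ll\uy_{i+1}$, $\uy_i\gg L^{4/5}$ and $\sqrt{\uy_iL}\ll\oy_i$. An \emph{$(n,i)$-arch} over $z$ is a set
\[
\big(\{z',z''\}\times[\uy_i,\oy_i]\big)\cup\big([z',z'']\times\{\oy_i\}\big),\qquad z-z',\ z''-z\in[\oy_i,2\oy_i],
\]
whose $10r$-neighborhood misses both $\cL_n$ and $\cP_{n+1}$.

\begin{lemma}\label{lem:arch}
Fix $J$. W.o.p., all but $C_ML/J$ points $z\in[\epsilon L,(1-\epsilon)L]$ have an $(n,i)$-arch with $n_0\le n\le n_1$ and $2\le i\le J+1$.
\end{lemma}

\begin{proof}
Consider the large contours of all levels in $(n_0,n_1]$. The strips $\{\uy_i/2\le x_2\le2\oy_i\}$ are disjoint. By Lemma~\ref{lem:contours}(ii), one of them contains contour length at most $C_ML/J$. Fix this $i$.

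If $\{x\}\times[\uy_i,\oy_i]$ is within distance $20r$ of a contour, then the strip contains contour length at least $r/2$ within horizontal distance $21r$ of $x$. So there are at most $C_ML/J$ such columns $x$. Consequently, for all but $C_ML/J$ points $z$, we can choose $z'$ and $z''$ among the other columns.

By Lemma~\ref{lem:contours}(i), the contours have diameter much larger than $\oy_i$. So if $[z-2\oy_i,z+2\oy_i]\times\{\oy_i\}$ is within distance $20r$ of one, the strip contains contour length at least $\oy_i/4$ within horizontal distance $3\oy_i$ of $z$. This again excludes at most $C_ML/J$ points.

For each remaining $z$ we have an arch-shaped set at distance more than $20r$ from all these contours. Let $n$ be the highest level in $(n_0,n_1]$ with a large contour surrounding it, or $n=n_0$ if there is none. Its $10r$-neighborhood misses $\cP_{n+1}$. It misses $\cL_n$ by Lemma~\ref{lem:contours}(iii) or by~\eqref{eq:stage1}.
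\end{proof}

Choose $J\ge C_M/\epsilon$. For $z\in[\epsilon L,(1-\epsilon)L]$, let $\cA_n(z)$ be the event that $n$ is the least level in $[n_0,n_1]$ for which $z$ has an $(n,i)$-arch with $2\le i\le J+1$. For other $z$, let it be empty. These events are determined by the heights in $\{x_2\ge L^{4/5}\}$, and Proposition~\ref{prop:apriori}(i) holds.

\subsection{The surface below an arch}
It remains to prove Proposition~\ref{prop:apriori}(ii). Fix $n,i,z',z''$, drop the index $i$, and work on the event that they define an arch over $z$. Steps 1 and 2 below fail with probability $L^{-\omega(1)}$, so a union bound over these choices is harmless.

\emph{Step 1: the levels up to $n$ are close to the side.} We show by induction on $j\in[n_0,n]$ that $[z',z'']\times[y_j,\oy]$ misses $\cL_j$, where $y_j=(1+3(j-n_0))\uy$. For $j=n_0$ this is part of~\eqref{eq:stage1}.

For $j>n_0$, take $R=[z',z'']\times[y_{j-1},\oy]$ and $v=y_{j-1}+2\uy$. By the induction hypothesis and the arch, $R$ satisfies~\eqref{eq:ring} for the levels $j-1$ and $j$. By~\eqref{eq:compare}, the field dominates $\pi_\Lambda^{j-1+g_{v+10r}}$, with no wall. By Proposition~\ref{prop:walk} and~\eqref{eq:restrict}, its polymer stays w.o.p.\ within distance $\uy/2$ of height $v$. So~\eqref{eq:bulk} excludes $\cL_j$ from $R^\circ$ above height $y_j$, and the arch excludes it from $R\setminus R^\circ$ above that height. This completes the induction.

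Now apply Lemma~\ref{lem:descent} for $j=n_0+1,\dots,n$, with $b=b_{j-1}$, $v=y_n$ and $u=r$. The length lost is $O(\sqrt{\uy L})=o(\oy)$. Together with~\eqref{eq:stage1}, this shows that
\begin{equation}\label{eq:stage1b}
[z-L^{3/4},z+L^{3/4}]\times[b_j,\sqrt L]\quad\text{misses }\cL_j,\qquad\text{for all }j_0\le j\le n .
\end{equation}
In particular $n_*(z)\ge n$, by~\eqref{eq:dual}.

\emph{Step 2: level $n+1$ is far away.} First, $\max h\le r$ w.o.p. Indeed $\P_L\preceq\bpi_{\Lambda_L}^{\lfloor r/2\rfloor}$, and Lemma~\ref{lem:spike} applies to the latter measure.

Let $R=[z',z'']\times[1,\oy]$. Reveal $h$ outside $R$, on its top and vertical sides, on the components of $R\cap\{h>n\}$ that meet the arch, and on their neighbors. These components are small, since the arch misses $\cP_{n+1}$. The unrevealed set $\Lambda$ is hole-free. Its boundary values are at most $n$, except at $2\uy$ sites under the arch, where they are at most $r$.

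Raise all boundary values to at least $n$, and then lower the exceptional ones to $n$. The second change alters probabilities by a factor at most $e^{Cr\uy}$. By Corollary~\ref{cor:peierls}(i) and~\eqref{eq:floorlow}, the set $\Lambda\cap\{h>n\}$ contains a $*$-path of diameter $\oy/2$ with probability at most
\[
\exp\big(Cr\uy-c\oy+C\oy^2/N_n\big)=L^{-\omega(1)} .
\]
By Lemma~\ref{lem:contours}(i), a site of $\cP_{n+1}$ within distance $e^{3\beta H}$ of $(z,0)$ would lie on such a path. Hence $n_*(z)=n$.

\emph{Step 3: removing the logarithm.} This step uses only~\eqref{eq:stage1b}, so it needs no union bound over arches. For $u\le2r$ and $j_0\le j\le n$, put
\[
b_j(u)=C_0N_{j_0}+\sum_{j_0<l\le j}(u+n-l)N_l^{1/3}.
\]
Let $\mathcal H(u)$ be the event that, for all these $j$, the set $\cL_j$ misses
\[
\{|x_1-z|\le uN_n^{2/3},\ b_j(u)\le x_2\le\sqrt L\}.
\]
For $u\in[r,2r]$, the event $\mathcal H(u)$ is implied by~\eqref{eq:stage1b}.

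Suppose that $\mathcal H(2u)$ holds. For $j=j_0+1,\dots,n$ in turn, apply Lemma~\ref{lem:descent} with $b=b_{j-1}(u)$ and $v=b_j(2u)$, and with $u+n-j$ in place of $u$. The total length lost at each end is
\[
C\sum_j\sqrt{b_j(2u)N_j}\le C\sqrt u\,N_n^{2/3},
\]
which is at most $uN_n^{2/3}$ for $u\ge C$. Therefore
\[
\P_L\big(\mathcal H(2u)\setminus\mathcal H(u)\big)\le\sum_{k\ge0}Cu\lambda^{2k/3}e^{-c(u+k)^{3/2}}+L^{-\omega(1)}\le Ce^{-cu}+L^{-\omega(1)} .
\]
Sum this over $u=T,2T,4T,\dots$ up to $r$. We find that $\mathcal H(T)$ holds on $\cA_n(z)$, outside an event of probability $Ce^{-cT}+o(1)$. Finally, $b_{n-k}(T)\le C(T+k)\lambda^{-k/3}N_n^{1/3}$ for $k\le H/2$. This proves (ii). \qed

\begin{thebibliography}{99}

\bibitem{BCG}
M.~Basu Roy Chowdhury, P.~Caputo, and S.~Ganguly.
\newblock Characterizing Gibbs states for area-tilted Brownian lines.
\newblock arXiv:2310.06817.

\bibitem{BEF}
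J.~Bricmont, A.~El~Mellouki, and J.~Fr\"ohlich.
\newblock Random surfaces in statistical mechanics: roughening, rounding, wetting,\dots
\newblock {\em J. Statist. Phys.}, 42:743--798, 1986.

\bibitem{CKL}
P.~Caddeo, Y.~H. Kim, and E.~Lubetzky.
\newblock On level line fluctuations of SOS surfaces above a wall.
\newblock arXiv:2309.09106.

\bibitem{CIV}
M.~Campanino, D.~Ioffe, and Y.~Velenik.
\newblock Ornstein--Zernike theory for finite range Ising models above $T_c$.
\newblock {\em Probab. Theory Related Fields}, 125:305--349, 2003.

\bibitem{CG}
P.~Caputo and S.~Ganguly.
\newblock Uniqueness, mixing, and optimal tails for Brownian line ensembles with geometric area tilt.
\newblock arXiv:2305.18280.

\bibitem{CIWa}
P.~Caputo, D.~Ioffe, and V.~Wachtel.
\newblock Confinement of Brownian polymers under geometric area tilts.
\newblock {\em Electron. J. Probab.}, 24, Paper No.~37, 2019.

\bibitem{CIWb}
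P.~Caputo, D.~Ioffe, and V.~Wachtel.
\newblock Tightness and line ensembles for Brownian polymers under geometric area tilts.
\newblock In {\em Statistical mechanics of classical and disordered systems}, pages 241--266. Springer, 2019.

\bibitem{CLMST14}
P.~Caputo, E.~Lubetzky, F.~Martinelli, A.~Sly, and F.~L. Toninelli.
\newblock Dynamics of $(2+1)$-dimensional SOS surfaces above a wall: slow mixing induced by entropic repulsion.
\newblock {\em Ann. Probab.}, 42:1516--1589, 2014.

\bibitem{CLMST16}
P.~Caputo, E.~Lubetzky, F.~Martinelli, A.~Sly, and F.~L. Toninelli.
\newblock Scaling limit and cube-root fluctuations in SOS surfaces above a wall.
\newblock {\em J. Eur. Math. Soc.}, 18:931--995, 2016.

\bibitem{CHKS}
J.~Chen, M.~Hegde, Y.~H. Kim, and C.~Serio.
\newblock The 1:2:3 scaling relation for SOS level lines.
\newblock arXiv:2612.07964.

\bibitem{CL}
J.~Chen and E.~Lubetzky.
\newblock The limiting law of the Discrete Gaussian level lines.
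\newblock Preprint, 2025.

\bibitem{DLZ}
A.~Dembo, E.~Lubetzky, and O.~Zeitouni.
\newblock On the limiting law of line ensembles of Brownian polymers with geometric area tilts.
\newblock arXiv:2201.01635.

\bibitem{EL}
D.~van Engelenburg and M.~Lis.
\newblock On the duality between height functions and continuous spin models.
\newblock {\em Probab. Math. Phys.}, 6:1291--1325, 2025.

\bibitem{FS}
J.~Fr\"ohlich and T.~Spencer.
\newblock The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas.
\newblock {\em Comm. Math. Phys.}, 81:527--602, 1981.

\bibitem{GW}
S.~Ganguly and V.~Winstein.
\newblock Correlation decay in area-tilted line ensembles.
\newblock arXiv:2608.05089.

\bibitem{Gin}
J.~Ginibre.
\newblock General formulation of Griffiths' inequalities.
\newblock {\em Comm. Math. Phys.}, 16:310--328, 1970.

\bibitem{GI}
L.~Greenberg and D.~Ioffe.
\newblock On an invariance principle for phase separation lines.
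\newblock {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 41:871--885, 2005.

\bibitem{HKS}
M.~Hegde, Y.~H. Kim, and C.~Serio.
\newblock Scaling limit and tail bounds for a random walk model of SOS level lines.
\newblock Preprint, 2025.

\bibitem{IOVW}
D.~Ioffe, S.~Ott, Y.~Velenik, and V.~Wachtel.
\newblock Invariance principle for a Potts interface along a wall.
\newblock {\em J. Stat. Phys.}, 180:832--861, 2020.

\bibitem{IST}
D.~Ioffe, S.~Shlosman, and F.~L. Toninelli.
\newblock Interaction versus entropic repulsion for low temperature Ising polymers.
\newblock arXiv:1407.3592.

\bibitem{Lam}
P.~Lammers.
\newblock A dichotomy theory for the height functions of the BKT transition.
\newblock arXiv:2211.14365.

\bibitem{LO}
P.~Lammers and S.~Ott.
\newblock Delocalisation and absolute-value-FKG in the solid-on-solid model.
\newblock {\em Probab. Theory Related Fields}, 188:63--87, 2024.

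\bibitem{NS}
P.~Ney and F.~Spitzer.
\newblock The Martin boundary for random walk.
\newblock {\em Trans. Amer. Math. Soc.}, 121:116--132, 1966.

\bibitem{PV}
C.-E. Pfister and Y.~Velenik.
\newblock Interface, surface tension and reentrant pinning transition in the 2D Ising model.
\newblock {\em Comm. Math. Phys.}, 204:269--312, 1999.

\bibitem{Serio}
C.~Serio.
\newblock Scaling limit for line ensembles of random walks with geometric area tilts.
\newblock {\em Electron. J. Probab.}, 28, 2023.

\bibitem{Shef}
S.~Sheffield.
\newblock Random surfaces.
\newblock {\em Ast\'erisque}, 304, 2005.

\bibitem{Stam}
A.~J. Stam.
\newblock Renewal theory in $r$ dimensions~I.
\newblock {\em Compositio Math.}, 21:383--399, 1969.

\end{thebibliography}

\end{document}
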